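\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bw}{\mathbf{w}}
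\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $L$ be any finite Galois extension of an imaginary quadratic field, or of an imaginary abelian field. We prove that $L(E/L,1)$ is a rational multiple of the period, as the Birch--Swinnerton-Dyer conjecture predicts. When this value is non-zero, we prove Deligne's conjecture for all the Artin twists of $E$ cut out by $L$. No solvability hypothesis is made, so the results apply to the division fields $\Q(E[N])$ for $N\geq 3$.

The proof needs the base change of the newform of $E$ to arbitrary number fields. We obtain this from the known totally real case, using a Poisson summation formula for Jacquet--Rallis orbital integrals.
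\end{abstract}

\title[Central $L$-values over Galois extensions]{On the central $L$-values of elliptic curves over Galois extensions of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve with invariant differential $\omega$, and put $\Omega=\int_{E(\C)}|\omega\wedge\bar\omega|$. For a totally imaginary number field $F$ of discriminant $d_F$, put
\[
\Omega_F=|d_F|^{-1/2}\,\Omega^{[F:\Q]/2}.
\]
The Birch--Swinnerton-Dyer conjecture predicts that $L(E/F,s)$ continues analytically to $s=1$ and that $L(E/F,1)/\Omega_F$ is rational. We verify this for a class of fields large enough that every number field is contained in one of them.

\begin{theorem}[Corollary~\ref{cor:bsd}]\label{thm:A}
Suppose that $E$ does not have complex multiplication. Let $K$ be an imaginary quadratic field, or any imaginary abelian extension of $\Q$, and let $L/K$ be a finite Galois extension. Then $L(E/L,s)$ extends meromorphically to $\C$, it is holomorphic at $s=1$, and
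\[
L(E/L,1)/\Omega_L\in\Q.
\]
\end{theorem}

\noindent For instance, one can take $K=\Q(\zeta_N)$ and $L=\Q(E[N])$ for any $N\geq 3$. These are the fields of $\GL_2$ Iwasawa theory, where the algebraicity of the central values of Artin twists is part of the conjectural framework of~\cite{CFKSV}.

There is an equivariant form of the theorem, which is the prediction of Deligne's conjecture~\cite{Del79}. For an Artin representation $\tau$ over a number field, view $\det\tau$ as a Hecke character and restrict it to the id\`eles of $\Q$. Let $g(\tau)$ be the Gauss sum of the resulting primitive Dirichlet character.

\begin{theorem}[Theorem~\ref{thm:deligne}]\label{thm:B}
In the situation of Theorem~\ref{thm:A}, suppose that $L(E/L,1)\neq 0$. Let $\tau$ be a representation of $\Gal(L/K)$, or a representation induced from any finite order Hecke character of a field between $K$ and $L$. Then
\[
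R(\tau)=\frac{L(E/K,\tau,1)}{g(\tau)\,\Omega_K^{\dim\tau}}
\]
is algebraic, and $R(\tau)^\iota=R(\tau^\iota)$ for all $\iota\in\Aut(\C)$.
\end{theorem}

Over abelian extensions of $\Q$, these statements follow from modularity~\cite{BCDT} and the theory of modular symbols~\cite{Shi77}. Bouganis and V.~Dokchitser~\cite{BD} treated the false Tate curve towers, which are solvable. For curves with complex multiplication one is dealing with Hecke characters, whose critical values over arbitrary totally imaginary fields were studied by Kings and Sprang~\cite{KS}.

For a general $L$, the first difficulty is to define $L(E/L,1)$. Caraiani and Newton~\cite{CN} proved the modularity of all elliptic curves over many imaginary quadratic fields, and~\cite{OAI} extends their theorem to every such field. Those arguments use Galois representations constructed from Shimura varieties, which are not available over a general extension of $K$. Base change for $\GL_2$ is in the literature for cyclic extensions~\cite{Lan80}, for cubic extensions~\cite{JPSS}, and, for classical newforms, for totally real fields~\cite{Die15}. A conditional approach to non-solvable extensions was proposed by Getz~\cite{Getz}. We need the following statement as a tool. Having no published reference for it, we prove it in full, and this takes up most of the paper.

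\begin{theorem}[Theorem~\ref{thm:bc}]\label{thm:C}
Let $\pi$ be the automorphic representation of an elliptic curve $E/\Q$ without complex multiplication, and let $F$ be a number field. There is a cuspidal automorphic representation of $\PGL_2(\A_F)$ which is the local base change of $\pi$ at every place, finite or infinite, that does not divide the conductor of $E$.
\end{theorem}

\begin{remark}
These results fall short of the natural goals in two ways.
\begin{enumerate}
\item The main problem left open by~\cite{CN,OAI} is the modularity of all elliptic curves over all number fields. We do not solve it. Our method uses in an essential way that $E$ is defined over $\Q$, and it says nothing about a general curve over a complex cubic field.
\item We do not prove that $L(E/F,1)/\Omega_F$ is rational for every totally imaginary $F$. The passage from Theorem~\ref{thm:C} to Theorem~\ref{thm:B} is a short argument with Brauer induction, and it gives no information when one of the auxiliary central values vanishes. For Galois $L/K$ this does no harm, because $L(E/L,1)$ then vanishes too.
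\end{enumerate}
\end{remark}

We now describe the proof of Theorem~\ref{thm:C}. Automorphy over $F$ amounts to an identity
\[
\sum_{\alpha\in F^\times}\varphi(\alpha)=\sum_{\alpha\in F^\times}(w\varphi)(\alpha)
\]
for vectors $\varphi$ in a Kirillov model, where $w$ is the Weyl element. We add up both sides over all algebras $\Q[t]/(f)$ of degree $d$. The result is a sum of orbital integrals of a function of a $d\times d$ matrix $X$ and a vector $x$, and $w$ becomes the Fourier transform in $x$. Base change in degrees less than $d$ implies that this sum is invariant under the Fourier transform in $X$. The two transforms commute, and the second one changes the signature of $f$. This carries the identity from totally real fields to all fields.

Several ingredients are borrowed. The orbital integrals are those of Jacquet and Rallis~\cite{JR}, twisted by characters. Their partial Fourier transforms and the action of the Weil representation were exploited by W.~Zhang~\cite{Zha14,Zha21}. Our induction is a global counterpart of the local inductions in~\cite{Zha14} and in Beuzart-Plessis's proof of the fundamental lemma~\cite{BP}. Summing over all fields of a given degree goes back to Jacquet and Zagier~\cite{JZ}. We deal with the bad primes by stability of $\gamma$-factors, as in~\cite{CKPSS}.

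Section~2 contains the local results. Section~3 proves the summation formula, and Section~4 deduces Theorem~\ref{thm:C} from it. Section~5 proves Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection*{Notation}
We fix $E$ and $\pi$ as in Theorem~\ref{thm:C}, and let $S$ be the set of primes of bad reduction, which is not empty. Let $\psi=\prod\psi_v$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. On an \'etale algebra we use $\psi\circ\tr$. We write $\cS(U)$ for the Schwartz--Bruhat space of a vector space $U$. If $U$ has a non-degenerate symmetric form $(\ ,\ )$, then $\hat s(y)=\int s(x)\psi((x,y))\,dx$, for the self-dual measure. We put $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Automorphic $L$-functions have centre $1/2$, and at infinite places we work with smooth vectors.

\section{Orbital integrals}

\subsection{Preliminaries}

For each place $v$ of $\Q$ we choose a quadratic \'etale $\Q_v$-algebra $C$ and a unitary character $\mu$ of $C^\times$.
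\begin{itemize}
\item If $v=\infty$, then $C=\C$ and $\mu(z)=z/|z|$.
\item If $v=p\notin S$, then $C=\Q_p\times\Q_p$ and $\mu=(\omega_p,\omega_p^{-1})$, where $\pi_p=\omega_p\boxplus\omega_p^{-1}$. Hasse's bound shows that $\omega_p$ is unitary.
\item If $v=p\in S$, then $C=\Q_p\times\Q_p$ and $\mu=1$.
\end{itemize}
These data need not come from anything global. For an \'etale $\Q_v$-algebra $A$, let $N:A\otimes C\to C$ be the norm. Let $\sigma_A$ be the representation of $\PGL_2(A)$ attached to $\mu\circ N$, and let $\cK(A)$ be its Kirillov model. For $v\notin S$, it is the base change of $\pi_v$. For an \'etale $\Q$-algebra $A$, we put $\sigma_A=\bigotimes_v\sigma_{A_v}$.

We recall the Weil representation model of $\sigma_A$~\cite[\S\S1, 3--6]{JL}. Let $M$ be a free $A\otimes C$-module with basis element $x_1$ and a non-degenerate Hermitian form $h$. Let $T$ be the group of $t\in A\otimes C$ with $t\bar t=1$. For $s\in\cS(M)$, put
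\[
\kappa(s)(\alpha)=|\alpha|^{1/2}\int_T s(tzx_1)\,\mu(N(tz))\,dt\qquad\text{if }\alpha=h(zx_1,zx_1)\in A^\times,
\]
and put $\kappa(s)(\alpha)=0$ for the other $\alpha\in A^\times$. Then $\kappa(s)\in\cK(A)$, and
\begin{equation}\label{eq:weil}
w\kappa(s)=\gamma\,\kappa(\hat s).
\end{equation}
Here the Fourier transform is taken for the form $\tr(h(x,y)+h(y,x))$, and $\gamma$ is the Weil index of $x\mapsto\psi(\tr h(x,x))$. When $v$ is finite, $\kappa$ is surjective.

\subsection{Matrices and vectors}

Let $(V,\langle\ ,\ \rangle)$ be a non-degenerate Hermitian $C$-module of rank $d$. Let $G$ be its unitary group and $\h$ its space of self-adjoint operators. Give $W=\h\times V$ the $G$-invariant form
\[
((X,x),(Y,y))=\tr XY+\langle x,y\rangle+\langle y,x\rangle .
\]
If $v=p$, we identify $V=\Q_p^d\times\Q_p^d$, $G=\GL_d(\Q_p)$ and $\h=M_d(\Q_p)$. We give $\GL_d(\Z_p)$ volume one, we call the characteristic function of $W(\Z_p)$ \emph{basic}, and we put $\gamma(V)=\varepsilon(V)=1$. If $v=\infty$ and $V$ has signature $(a,b)$, we put
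\[
\gamma(V)=i^{a-b},\qquad \varepsilon(V)=e^{\pi i((a-b)^2-d)/4}.
\]
On $\cS(W)$, let $\bw$ be $\gamma(V)$ times the Fourier transform in $x$, and let $\bF$ be $\varepsilon(V)$ times the Fourier transform in $X$. These two operators commute.

The \emph{invariants} of $(X,x)$ are the characteristic polynomial $f\in\Q_v[t]$ of $X$ and the vector $m=(m_0,\dots,m_{d-1})$, where $m_i=\langle X^ix,x\rangle$. The determinant $\Delta=\det(m_{i+j})_{0\leq i,j<d}$ is a polynomial in $(f,m)$ with integer coefficients. We call $(X,x)$, or $(f,m)$, \emph{regular} if $\Delta\neq0$. This means that $x,Xx,\dots,X^{d-1}x$ is a basis of $V$. Let $\delta(X,x)\in C^\times$ be its determinant with respect to a fixed basis, which is the standard one if $v=p$. The Gram matrix and the matrix of $X$ in the basis $(X^ix)$ depend only on $(f,m)$. So the points with given regular invariants form at most one $G$-orbit, which is closed and free. For $\Phi\in\cS(W)$ and regular $(f,m)$, define
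\[
O(\Phi;f,m)=\int_G\Phi(gXg^{-1},gx)\,\mu(\det g\cdot\delta(X,x))\,dg
\]
if some $(X,x)$ has these invariants, and $O(\Phi;f,m)=0$ otherwise.

When we integrate over a closed real orbit $G/H$, we use measurable coset representatives whose norms grow polynomially along the orbit. These exist because the least norm of a representative is a locally bounded semi-algebraic function on the orbit. With this choice, the integrals in the next two proofs converge in Schwartz space. In the $p$-adic case they are finite sums.

\begin{lemma}\label{lem:kirillov}
Let $f$ be separable, and put $A=\Q_v[t]/(f)$. Identify $m$ with the element $\alpha\in A$ for which $m_i=\tr(t^i\alpha)$. For $\alpha\in A^\times$, put $\varphi_{\Phi,f}(\alpha)=|\alpha|^{1/2}O(\Phi;f,\alpha)$.
\begin{enumerate}
\item We have $\varphi_{\Phi,f}\in\cK(A)$ and $\varphi_{\bw\Phi,f}=w\varphi_{\Phi,f}$.
\item If $v=p$, every vector of $\cK(A)$ has the form $\varphi_{\Phi,f}$. If moreover $f\in\Z_p[t]$ has unit discriminant and $\Phi$ is basic, then $\varphi_{\Phi,f}$ is the spherical vector with value $1$ at $1$.
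\end{enumerate}
\end{lemma}

\begin{proof}
An element $X\in\h$ with characteristic polynomial $f$ makes $V$ a free $A\otimes C$-module of rank one. It has a Hermitian form $h$ with $\langle x,y\rangle=\tr h(x,y)$, and $\alpha=h(x,x)$. The centralizer of $X$ in $G$ is $T$, and $\delta(X,zx)=N(z)\delta(X,x)$. Therefore $\varphi_{\Phi,f}$ is a linear combination, over the finitely many conjugacy classes of such $X$, of the functions $\kappa(s_{\Phi,X})$, where
\[
s_{\Phi,X}(x)=\int_{G/T}\Phi(gXg^{-1},gx)\,\mu(\det g)\,dg .
\]
The coefficients do not depend on $\Phi$. The map $\Phi\mapsto s_{\Phi,X}$ commutes with the Fourier transform in $x$, and the Weil index is $\gamma(V)$ for every $X$. So (1) follows from~\eqref{eq:weil}.

For (2), let $\Phi$ be the product of a given $s\in\cS(V)$ and the characteristic function of a small neighbourhood of $X$. Then $\varphi_{\Phi,f}$ is a non-zero multiple of $\kappa(s)$. In the unramified case we take $X$ integral. The $X$-stable lattices form one $T$-orbit, so only $\GL_d(\Z_p)T$ contributes to $s_{\Phi,X}$, and we get a spherical vector. Its value at $1$ is the volume of $\GL_d(\Z_p)$.
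\end{proof}

We next pass from rank $d$ to rank $d-1$. Let $e\in V$ have $n=\langle e,e\rangle\neq0$. Let $V'=e^\perp$, with the form $n^{-1}\langle\ ,\ \rangle$, and use primes for the objects attached to $V'$. For $X\in\h$ write $Xe=ae+x'$ with $x'\in V'$, and let $X'\in\h'$ be the compression of $X$ to $V'$. Then
\begin{equation}\label{eq:blocks}
\h\longrightarrow W'\times\Q_v,\qquad X\longmapsto(X',x',a),
\end{equation}
is a $G'$-equivariant isometry, for the form $(a,b)\mapsto ab$ on $\Q_v$. If $(f',m')$ are the invariants of $(X',x')$ and $(f,m)$ those of $(X,e)$, then
\begin{equation}\label{eq:euclid}
\sum_{i\geq0}m_it^{-i-1}=n\frac{f'}{f},\qquad \frac{f}{f'}=t-a-\sum_{i\geq0}m_i't^{-i-1}.
\end{equation}
(Here $f'$ is not a derivative.) These formulas give a bijection between regular $(f,m)$ with $m_0=n$ and triples $(f',m',a)$ with $(f',m')$ regular. For $n\in\Q^\times$, the bijection matches the rational points on the two sides.

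\begin{lemma}\label{lem:descent}
There is a linear map $\Phi\mapsto\Phi_n$ from $\cS(W)$ to $\cS(W'\times\Q_v)$ with the following properties.
\begin{enumerate}
\item If $m_0=n$, then $O(\Phi;f,m)=O(\Phi_n(\cdot,a);f',m')$.
\item The function $(\bF\Phi)_n$ is the Fourier transform in $a$ of $\bF'\bw'\Phi_n$.
\item If $v=p$, $e$ is integral, $n$ is a unit and $\Phi$ is basic, then $\Phi_n$ is the characteristic function of $W'(\Z_p)\times\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\delta(X,e)=c\,\delta(X',x')$ for a constant $c$. Using~\eqref{eq:blocks}, put
\[
\Phi_n(X)=\mu(c)\int_{G/G'}\Phi(gXg^{-1},ge)\,\mu(\det g)\,dg .
\]
Then (1) is Fubini's theorem. Property (3) holds because $\GL_d(\Z_p)$ is transitive on the integral vectors of norm $n$. The construction commutes with the Fourier transform in $X$, so (2) reduces to $\varepsilon(V)=\varepsilon(V')\gamma(V')$. At $v=\infty$, let $r$ and $r'$ be the values of $a-b$ for $V$ and $V'$. Then $r'=\operatorname{sgn}(n)r-1$, and so $r'^2-(d-1)+2r'=r^2-d$, as required.
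\end{proof}

\subsection{Test functions at the bad primes}

Let $v=p\in S$. We use rapidly oscillating test functions at $p$. They remove all the singular terms from the global sums, and they do not see the difference between $\pi_p$ and $\sigma_{\Q_p}$.

\begin{defn}
Let $U$ be a quadratic space over $\Q_p$. A \emph{wave family} with centre $(u;u^*)\in U\times U$ consists of $\Phi_j\in\cS(U)$ and $T_j\in\Q_p^\times$, with $|T_j|\to\infty$, such that $T_j^{-1}\supp\Phi_j$ and $T_j^{-1}\supp\hat\Phi_j$ are eventually contained in any given neighbourhoods of $u$ and $u^*$.
\end{defn}

\noindent The condition on $\hat\Phi_j$ says that, for every compact $B\subset U$ and all large $j$,
\begin{equation}\label{eq:wave}
\Phi_j(y+T_j^{-1}b)=\psi(-(b,u^*))\,\Phi_j(y)\qquad(b\in B,\ y\in U).
\end{equation}
Suppose that $U=U_1\perp U_2$. It follows that fixing the second variable, at a value which may depend on $j$, gives a wave family with centre $(u_1;u_1^*)$. The Fourier transform in the first variable gives a wave family with centre $(u_1^*,u_2;-u_1,u_2^*)$. Accordingly, for $\xi=(X,x;Y,y)\in W\times W$ we write
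\[
\bF\xi=(Y,x;-X,y),\qquad \bw\xi=(X,y;Y,-x).
\]

Let $\cZ_d$ be the variety of $(u;u^*)\in W\times W$ such that $u$ is regular and $(Zu,u^*)=0$ for all $Z\in\Lie G$. It is a vector bundle over the regular locus of $W$. So it is smooth and irreducible, and every non-empty Zariski open subset is dense in $\cZ_d(\Q_p)$. The maps $\bF$ and $\bw$ preserve the defining equations and send the points $(u;u)$ of $\cZ_d$ into $\cZ_d$. They are therefore birational automorphisms of $\cZ_d$.

Let $\cU_d\subset\cZ_d$ be the non-empty open set on which $X$ is regular semisimple and $(X,y)$ is regular. If $\xi\in\cZ_d$ and $\langle x,x\rangle\neq0$, decompose $X$ and $Y$ by~\eqref{eq:blocks} with $e=x$, and put $\xi'=(X',x';Y',y')$. This lies in $\cZ_{d-1}$, because $\Lie G'$ kills $x$. Every point of $\cZ_{d-1}$ arises in this way, because a linear form on $\Lie G$ which vanishes on $\Lie G'$ can be written as $Z\mapsto(Zx,y)$. Hence we get non-empty $G$-stable Zariski open sets $\cV_d\subset\cZ_d$ by putting $\cV_0=\cZ_0$ and
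\[
\cV_d=\{\xi:\ \langle x,x\rangle\neq0,\ \xi'\in\cU_{d-1},\ \bw\xi'\in\cV_{d-1}\}.
\]

Let $A=\prod A_k$ be a product of fields. We call $\varphi\in C_c^\infty(A^\times)$ \emph{$M$-ramified} if its average under $1+p^M\cO_{A_k}$ is zero for each $k$.

\begin{lemma}\label{lem:ramified}
Let $(\Phi_j)$ be a wave family with centre in $\cU_d$, and let $M\geq1$. For all large $j$, the polynomials $f$ which occur on $\supp\Phi_j$ are separable, and each $\varphi_{\Phi_j,f}$ is $M$-ramified and supported in one coset of $\cO_A^\times$.
\end{lemma}

\begin{proof}
Let the centre be $(X,x;Y,y)$ and put $A=\Q_p[X]$. A matrix occurring in the support is conjugate, by an element close to $1$, to some $X_j\in A$ with $X_j/T_j$ close to $X$. Its characteristic polynomial is separable and determines $X_j$. By the proof of Lemma~\ref{lem:kirillov}, it is enough to consider $\kappa(s_j)$ for a wave family $(s_j)$ on $V$ with centre $(x;y)$.

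Write $V=A\times A$ with $\alpha=z_1z_2$. The components of $x=(x_1,x_2)$ and $y=(y_1,y_2)$ are invertible. On the support of $s_j$ we have $\alpha\in T_j^2x_1x_2\cO_A^\times$. Choose a fractional ideal $\mathfrak b$ of $A_k$ on which $b\mapsto\psi(\tr bx_1y_2)$ is non-trivial. For large $j$ and $b\in\mathfrak b$, formula~\eqref{eq:wave} gives
\[
s_j\big((1+T_j^{-2}b)z_1,z_2\big)=\psi(-\tr bx_1y_2)\,s_j(z_1,z_2).
\]
So $\kappa(s_j)$ has average zero under $1+T_j^{-2}\mathfrak b$, which is a subgroup of $1+p^M\cO_{A_k}$ for large $j$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
For $(u;u^*)\in\cZ_d(\Q_p)$, there is a wave family with centre $(u;u^*)$ such that the orbital integral of $\Phi_j$ at $T_ju$ is non-zero for large $j$.
\end{lemma}

\begin{proof}
Take $\Phi_j(y)=\psi(-T_j(y,u^*))\mathbf 1_B(y-T_ju)$, where $B$ is a ball about $0$ of small fixed radius $\rho$. The orbit map of $u$ is a closed embedding. So the elements $g$ which contribute to the integral satisfy $\|g-1\|\ll\rho/|T_j|$. The equations of $\cZ_d$ then give $|T_j^2(gu-u,u^*)|\ll\rho^2$. For small $\rho$ the integrand is constant on its support, since $\mu=1$.
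\end{proof}

\subsection{Changing the signature}

Now let $v=\infty$. Let $\h^{\mathrm{re}}\subset\h$ be the open cone of operators with distinct real eigenvalues. Put
\[
\cN=\{\Phi\in\cS(W):\ \supp\bF\Phi\subset\h^{\mathrm{re}}\times V\}.
\]
For a Kirillov function $\varphi$, local or global, write $Z(\varphi,\chi,s)=\int\varphi(\alpha)\chi(\alpha)|\alpha|^{s-1/2}\,d^\times\alpha$.

\begin{prop}\label{prop:real}
Let $f\in\R[t]$ be separable, and suppose that $A=\R[t]/(f)$ is not a field. Let $V=A\otimes\C$, with the form $\tr(x\bar y)$. For every unitary character $\chi$ of $A^\times$ and every $s$ with $0<\Re s<1$, there is $\Phi\in\cN$ with $Z(\varphi_{\Phi,f},\chi,s)\neq0$.
\end{prop}

\begin{proof}
The functional $D(\Phi)=Z(\varphi_{\Phi,f},\chi,s)$ is a tempered distribution on $W$. Suppose that it kills $\cN$. Then $\hat D$ is supported in the closed cone $(\h\setminus\h^{\mathrm{re}})\times V$. By~\cite[Lemma 8.1.7]{Hor}, no covector $(Y,y)$ with $Y\in\h^{\mathrm{re}}$ lies in the wave front set of $D$. We shall exhibit such a covector.

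Let $X$ be multiplication by $t$, and let $\theta_i$ be the roots of $f$, with $\theta_{\bar\imath}=\bar\theta_i$. In an eigenbasis for $X$ we have $\langle x,y\rangle=\sum x_i\bar y_{\bar\imath}$. Near the conjugacy class of $X$, the distribution $D$ is a non-zero multiple of
\[
\Phi\longmapsto\int_{G/T}\int_V\Phi(gXg^{-1},gx)\,\mu(\det g)\prod_ik_i(x_i)\,dx\,dg,
\]
where $k_i$ is a quasi-character of $\C^\times$ of modulus $|x_i|^{2\Re s-2}$. By Tate's local functional equation, the Fourier transform of $k_i$ is a non-zero multiple of a quasi-character, so it has full support.

Partition the indices into non-empty sets $I_1,I_2$ which are stable under conjugation, and write $V=V_1\perp V_2$ accordingly. Let $x\in V_1$ have $x_i\neq0$ for all $i\in I_1$. In suitable coordinates near $(X,x)$, the distribution $D$ is the product of a smooth non-vanishing function, a delta function in the directions transverse to the class of $X$, and $\prod_{j\in I_2}k_j(x_j)$. By~\cite[Theorem 8.1.8]{Hor}, its wave front set contains all the non-zero covectors at $(X,x)$ which are conormal to $G\cdot(\{X\}\times V_1)$. These are the pairs $(Y,y)$ with $y\in V_2$ and
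\[
[X,Y]=\langle\,\cdot\,,x\rangle y-\langle\,\cdot\,,y\rangle x .
\]
One solution is the self-adjoint matrix $B$ whose only non-zero entries are
\[
B_{ij}=-\frac{x_i\bar y_{\bar\jmath}}{\theta_i-\theta_j},\qquad B_{ji}=-\frac{y_j\bar x_{\bar\imath}}{\theta_i-\theta_j}\qquad(i\in I_1,\ j\in I_2),
\]
and we may add any element of $A$ to it.

Choose real numbers $c_i$ with $c_i=c_{\bar\imath}$ and no other coincidences. For $b\in A$ and small real $\epsilon\neq0$, put
\[
Y=\operatorname{diag}(c_i)+\epsilon B+\epsilon^2b .
\]
Then $(Y,\epsilon y)$ is conormal. The spectrum of $Y$ is stable under complex conjugation, so the eigenvalue near $c_i$ is real if $i=\bar\imath$. If $i\neq\bar\imath$, the two eigenvalues near $c_i$ are $c_i+\epsilon^2\lambda+o(\epsilon^2)$, where $\lambda$ runs over the eigenvalues of the $2\times2$ matrix
\[
H_{kl}=b_{kl}+\sum_{j\notin\{i,\bar\imath\}}\frac{B_{kj}B_{jl}}{c_i-c_j}\qquad(k,l\in\{i,\bar\imath\}).
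\]
Its diagonal entries are complex conjugate, so we can choose $b$ to make them zero. For $i\in I_1$, its other entries are $|x_i|^2R_i$ and $|x_{\bar\imath}|^2R_i$, where
\[
R_i=\sum_{j\in I_2}\frac{y_j\bar y_{\bar\jmath}}{(\theta_i-\theta_j)(\bar\theta_i-\theta_j)(c_i-c_j)} .
\]
This number is real, and it is non-zero for generic $y$. Thus $\lambda=\pm|x_ix_{\bar\imath}|R_i$. The two eigenvalues have different real parts, so they are not conjugate, and both are real. The same calculation applies to $I_2$ for generic $x$. Hence $Y\in\h^{\mathrm{re}}$, a contradiction.
\end{proof}

\section{A summation formula}

Fix a rank $d$. A \emph{test function} consists of a choice of Hermitian space $V_\infty$ of rank $d$ and a product $\Phi=\bigotimes_v\Phi_v$, with $\Phi_p$ basic for almost all $p$. The operators $\bw$ and $\bF$ act at all places. Define
\[
I_f(\Phi)=\sum_m\prod_vO(\Phi_v;f,m),\qquad I(\Phi)=\sum_fI_f(\Phi),
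\]
where $(f,m)$ runs over the regular invariants with rational coefficients.

\begin{lemma}\label{lem:convergence}
The double sum defining $I(\Phi)$ converges absolutely.
\end{lemma}

\begin{proof}
The non-zero terms have $(f,m)$ in a lattice, so $|\Delta|_\infty$ is bounded below. Parametrize an orbit by the matrix $P=(x,Xx,\dots,X^{d-1}x)$, whose Gram matrix is $(m_{i+j})$.

At $p$, both components of $P$ have bounded entries on the support of $\Phi_p$, and the product of their determinants is $\Delta$. Counting lattices gives $|O(\Phi_p;f,m)|\leq c_p|\Delta|_p^{-d^2}$, with $c_p=1$ when $\Phi_p$ is basic. So the product over all $p$ grows polynomially in $(f,m)$.

At infinity, choose the base point of the orbit by diagonalizing the Gram matrix. The norm of $g$ is then polynomially bounded in terms of $|\Delta|^{-1}$ and the norm of the corresponding point of $W$. Norm balls in $G$ have polynomial volume, so $O(\Phi_\infty;f,m)$ decreases rapidly.
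\end{proof}

Suppose that $f$ is separable and $A=\Q[t]/(f)$. By Lemma~\ref{lem:kirillov} and the product formula,
\begin{equation}\label{eq:theta}
I_f(\Phi)=\Theta_A(\varphi_{\Phi,f}),\qquad I_f(\bw\Phi)=\Theta_A(w\varphi_{\Phi,f}),
\end{equation}
where $\varphi_{\Phi,f}=\bigotimes_v\varphi_{\Phi_v,f}\in\sigma_A$ and $\Theta_A(\varphi)=\sum_{\alpha\in A^\times}\varphi(\alpha)$.

\begin{defn}
A number field $F$ is \emph{$c$-modular} if there is a cuspidal automorphic representation $\pi_F$ of $\PGL_2(\A_F)$ which agrees with $\sigma_F$ at all places not above $S$, and which has conductor exponent at most $c$ at all places above $S$.
\end{defn}

In the next two results, $(\Phi_{p,j})_j$ is a wave family with centre $\xi_p$, for each $p\in S$. A \emph{test function of index $j$} is one whose component at each $p\in S$ is $\Phi_{p,j}$.

\begin{lemma}\label{lem:w}
Fix $c$, and suppose that $\xi_p\in\cU_d$ for all $p\in S$. Then, for large $j$ and every test function $\Phi$ of index $j$, we have $I_f(\bw\Phi)=I_f(\Phi)$ whenever $f$ is inseparable or $\Q[t]/(f)$ is a product of $c$-modular fields.
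\end{lemma}

\begin{proof}
If $f$ is inseparable, both sides vanish by Lemma~\ref{lem:ramified}.

Let $k/\Q_p$ have degree at most $d$, and let $\Pi$ be a generic irreducible representation of $\PGL_2(k)$ of conductor exponent at most $c$. By~\cite[Proposition 3.8]{JL}, there is $M$ such that
\[
\gamma(s,\Pi\otimes\chi,\psi)=\gamma(s,\chi,\psi)^2
\]
whenever $\chi$ is non-trivial on $1+p^M\cO_k$. One $M$ serves for all $k$ and $\Pi$. Indeed, there are finitely many $k$ and finitely many such discrete series, and for $\Pi=\nu\boxplus\nu^{-1}$ an unramified twist of $\nu$ does not change the left side.

By the local functional equation, $w$ acts on an $M$-ramified function in the same way in the Kirillov models of $\Pi$ and of $\sigma_k$. By Lemma~\ref{lem:ramified}, we may therefore regard $\varphi=\varphi_{\Phi,f}$ as a vector in the product of the cuspidal representations $\pi_F$, without changing $w\varphi$. The two sums in~\eqref{eq:theta} are the values of the associated cusp form at $1$ and at $w$, so they are equal.
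\end{proof}

\begin{prop}\label{prop:poisson}
Suppose that, for some $c$, all number fields of degree less than $d$ are $c$-modular. Suppose that $\xi_p\in\cV_d$ for all $p\in S$. Then, for large $j$ and every test function $\Phi$ of index $j$, we have
\[
I(\bF\Phi)=I(\Phi).
\]
\end{prop}

\begin{proof}
We use induction on $d$; there is nothing to prove for $d=0$. For large $j$, the terms with $m_0=0$ vanish on both sides, because of the supports at $S$. So fix $n\in\Q^\times$. We may assume that $V_\infty$ represents $n$. By~\eqref{eq:euclid} and Lemma~\ref{lem:descent}(1), the terms of $I(\Phi)$ with $m_0=n$ add up to
\[
\sum_{a\in\Q}I(\Phi_{n,a}),\qquad \Phi_{n,a}=\Phi_n(\cdot,a),
\]
where $\Phi_{n,a}$ is a test function of rank $d-1$. By Lemma~\ref{lem:descent}(2) and ordinary Poisson summation in $a$, the corresponding terms of $I(\bF\Phi)$ add up to $\sum_aI(\bF\bw\Phi_{n,a})$. The estimates of Lemma~\ref{lem:convergence} justify the rearrangements. It is therefore enough to show that
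\begin{equation}\label{eq:two}
I(\Phi_{n,a})=I(\bw\Phi_{n,a})=I(\bF\bw\Phi_{n,a})
\end{equation}
for large $j$, uniformly in $\Phi$, $n$ and $a$. We are free to choose the vectors $e$ and the coset representatives in Lemma~\ref{lem:descent}.

Let $p\in S$ and $\xi_p=(X,x;Y,y)$. We need only consider values of $n$ which occur on the support of $\Phi_{p,j}$. For these, $n=t^2\langle x,x\rangle$ with $t/T_j$ close to $1$, and we take $e=tx$. After rescaling $V'$ by $t$, the isometry~\eqref{eq:blocks} is the one defined by $x$. A coset contributing to $(\Phi_{p,j})_n$ has $ge/T_j$ close to $x$, so we can choose its representative close to $1$. With these choices, for any sequence $(n_j,a_j)$, the functions $(\Phi_{p,j})_{n_j,a_j}$ form a wave family with centre $\xi_p'$.

If~\eqref{eq:two} failed for infinitely many $j$, we would obtain wave families of this kind along which it always fails. But $\xi'_p\in\cU_{d-1}$ and $\bw\xi'_p\in\cV_{d-1}$. So the first equality eventually holds by Lemma~\ref{lem:w}, and the second by the induction hypothesis.
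\end{proof}

\section{Base change}

We now prove Theorem~\ref{thm:C}, with a bound on the level that is needed for the induction.

\begin{theorem}\label{thm:bc}
For every $d$ there is $c$ such that all number fields of degree at most $d$ are $c$-modular.
\end{theorem}

Dieulefait~\cite{Die15} proved that every classical newform of weight at least two has a base change to every totally real field. By local-global compatibility~\cite{Car,Tay}, the conductor of this base change is bounded in terms of $E$ and the degree. So the theorem holds for totally real fields. It holds for quadratic fields by~\cite{Lan80}.

We now let $d\geq3$, assume the theorem in lower degrees, and fix a field $F$ of degree $d$. Note that $F\otimes\R$ is not a field.

\subsection{An identity for some vectors}

For $p\in S$, choose $\xi_p\in\cZ_d(\Q_p)$, with first entry $X_p$, such that
\[
\Q_p[X_p]\cong F\otimes\Q_p,\qquad \xi_p,\ \bF\xi_p\in\cU_d,\qquad \xi_p,\ \bw\xi_p\in\cV_d .
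\]
This is possible because the first condition defines a non-empty $p$-adically open set and the others define a dense one. Take the wave families of Lemma~\ref{lem:nonzero}, and let $j$ be large.

By weak approximation, choose $\theta\in F$ very close to $T_jX_p$ for all $p\in S$. Its characteristic polynomial $f_0$ is separable, so $F=\Q[t]/(f_0)$. Put
\[
\varphi_S=\bigotimes_{p\in S}\varphi_{\Phi_{p,j},f_0}.
\]
Orbital integrals are locally constant on the regular locus. So $\varphi_S$ is non-zero, and it is independent of $\theta$ if the approximation is good enough. Thus $\varphi_S$ depends only on $j$ and the algebras $F\otimes\Q_p$. All the lower bounds that we impose on $j$ also depend only on these algebras.

\begin{lemma}\label{lem:some}
Let $\varphi=\varphi_\infty\otimes\varphi_S\otimes\varphi^{S,\infty}\in\sigma_F$. Suppose that $\varphi_\infty=\varphi_{\Phi_\infty,f_0}$ with $\Phi_\infty\in\cN$, for $V_\infty$ as in Proposition~\ref{prop:real}. Then
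\begin{equation}\label{eq:identity}
\sum_{\alpha\in F^\times}\varphi(\alpha t)=\sum_{\alpha\in F^\times}(w\varphi)(\alpha t^{-1})\qquad\text{for all }t\in\A_F^\times .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is a pure tensor. By Lemma~\ref{lem:kirillov}, $\varphi=\varphi_{\Phi,f_0}$ for a test function $\Phi$ of index $j$ with the given $\Phi_\infty$. Only polynomials with real roots contribute to $I(\bF\Phi)$ and $I(\bw\bF\Phi)$, so Lemma~\ref{lem:w} shows that these are equal. Using Proposition~\ref{prop:poisson} twice, we get
\[
I(\Phi)=I(\bF\Phi)=I(\bw\bF\Phi)=I(\bF\bw\Phi)=I(\bw\Phi).
\]
Fix a prime $q\notin S$. The equality still holds if we multiply $\Phi_q$ by the characteristic function of the condition $f\equiv f_0\pmod{q^r}$. Let $r\to\infty$. By Lemma~\ref{lem:convergence} and dominated convergence, $I_{f_0}(\Phi)=I_{f_0}(\bw\Phi)$. This is~\eqref{eq:identity} for $t=1$.

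Since $\varphi^{S,\infty}$ is arbitrary, \eqref{eq:identity} holds for all $t$ with trivial components above $S$ and $\infty$. Both sides are continuous and invariant under $F^\times$, so weak approximation gives it for all $t$.
\end{proof}

\subsection{The twisted $L$-functions}

By Lemma~\ref{lem:ramified}, for a unitary Hecke character $\chi$ of $F$ the function $Z(\varphi_S,\chi,s)$ is either zero or a nowhere vanishing exponential. Let $\cX_j$ be the set of $\chi$ for which it is not zero. These characters are ramified at every place above $S$. Their conductors there are bounded for fixed $j$ and tend to infinity with $j$. So we can fix five large indices, depending only on the algebras $F\otimes\Q_p$, for which the sets $\cX_j$ are disjoint.

Let $\Lambda(s,\chi)$ be the product of the local $L$-factors of $\sigma_F\otimes\chi$ at the places not above $S$, including the infinite ones. It converges absolutely for $\Re s>1$.

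\begin{lemma}\label{lem:entire}
For at least one of the five indices $j$, the following holds for all $\chi\in\cX_j$. The function $\Lambda(s,\chi)$ is entire, and
\[
\Lambda(s,\chi)=\epsilon(s,\sigma_F\otimes\chi)\,\Lambda(1-s,\chi^{-1}).
\]
\end{lemma}

\begin{proof}
Take $\varphi$ as in Lemma~\ref{lem:some}. By~\eqref{eq:identity}, the sum $\sum_\alpha\varphi(\alpha t)$ decreases rapidly as $|t|$ tends to $0$ or $\infty$. So $Z(\varphi,\chi,s)$ is entire and bounded in vertical strips, and it equals $Z(w\varphi,\chi^{-1},1-s)$. Choose $\varphi^{S,\infty}$ so that its local zeta integrals are the local $L$-factors. Proposition~\ref{prop:real} and the local functional equations now show that $\Lambda(s,\chi)$ is meromorphic, satisfies the functional equation, and has no pole with $0<\Re s<1$. Since $\Lambda(\bar s,\chi^{-1})=\overline{\Lambda(s,\chi)}$, it remains to exclude poles on $\Re s=1$.

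Suppose that each of the five sets contains a character with such a pole. After twisting by powers $|\cdot|^{it}$, we have five distinct characters $\chi_k$ with a pole at $s=1$. Let $\lambda(\p)\in[-2,2]$ be the normalized Hecke eigenvalues of $\sigma_F$. As $s\to1^+$, we get
\[
\sum_\p\lambda(\p)\,\Re\sum_{k=1}^5\chi_k(\p)\,N\p^{-s}\geq(5+o(1))\log\frac1{s-1}.
\]
By the Cauchy--Schwarz inequality and the orthogonality of Hecke characters, the left side is at most $(2\sqrt5+o(1))\log\frac1{s-1}$. This is impossible.
\end{proof}

From now on, $j$ is an index given by Lemma~\ref{lem:entire}.

\begin{lemma}\label{lem:all}
We have $\Theta_F(\varphi)=\Theta_F(w\varphi)$ for every $\varphi\in\sigma_F$ of the form $\varphi_S\otimes\varphi^S$.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is a pure tensor. If $\chi\notin\cX_j$, then $Z(\varphi,\chi,s)$ and $Z(w\varphi,\chi^{-1},1-s)$ both vanish. If $\chi\in\cX_j$, they are entire and equal, by Lemma~\ref{lem:entire} and the local theory~\cite{JL,Jac}. By Mellin inversion~\cite[Lemma 11.3.1]{JL}, it is enough to show that they are bounded in vertical strips.

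Let $\varphi^0$ be as in Lemma~\ref{lem:some}, with the same finite part as $\varphi$ and with $Z(\varphi^0_\infty,\chi,s)$ not identically zero. Then
\[
Z(\varphi,\chi,s)=Z(\varphi^0,\chi,s)\,\frac{Z(\varphi_\infty,\chi,s)}{Z(\varphi^0_\infty,\chi,s)} .
\]
In any vertical strip, the archimedean integrals are bounded away from finitely many poles. So on a strip of any width $\ell$, the entire function $Z(\varphi,\chi,s)$ is a quotient of bounded holomorphic functions. Hence $\log^+|Z(\varphi,\chi,s)|$ has a harmonic majorant there. By Harnack's inequality, it is $O(e^{\pi|\Im s|/\ell})$ on closed substrips. The function $Z(\varphi,\chi,s)$ is bounded on vertical lines far to the right, and by the functional equation also on lines far to the left. Taking $\ell$ larger than the distance between two such lines, we conclude by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{The end of the proof of Theorem~\ref{thm:bc}}

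We finish with the usual argument for a converse theorem, keeping track of the level. Let $H=\PGL_2$, with upper triangular Borel subgroup $B$ and lower unipotent subgroup $U^-$. Let $K_S$ be a principal congruence subgroup of $H(F_S)$, of positive level at every place, which fixes $\varphi_S$. Choose a non-zero vector $\varphi^S$ which is finite under a maximal compact subgroup. Let $\mathcal W$ be the Whittaker function of $\varphi_S\otimes\varphi^S$, and put
\[
\phi(g)=\sum_{\alpha\in F^\times}\mathcal W\left(\left(\begin{smallmatrix}\alpha&0\\0&1\end{smallmatrix}\right)g\right).
\]
This function has moderate growth. It is left invariant under $B(F)$ and right invariant under $K_S$. It is non-zero on $H(\A_F^S)$, as its Fourier expansion shows. By Lemma~\ref{lem:all}, $\phi(wg)=\phi(g)$ for $g\in H(\A_F^S)$.

Put $\Gamma=H(F)\cap K_S$. The restriction of $\phi$ to $H(\A_F^S)$ is invariant under $\Gamma\cap B(F)$. It is also invariant under $\Gamma\cap U^-(F)$, since $w$ conjugates $U^-$ into $B$. These two groups generate $\Gamma$, by the Iwahori factorization. By weak approximation, $H(\A_F)=H(F)K_SH(\A_F^S)$. So the restriction extends to a non-zero automorphic form on $H(\A_F)$, which is fixed by $K_S$ and generates $\sigma_F^S$ away from $S$.

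Suppose that this form had a non-zero constant term. Then its Hecke eigenvalues and infinitesimal character would be those of $\nu\boxplus\nu^{-1}$ for a Hecke character $\nu$, and $\nu|\cdot|^{1/2}$ would be algebraic. By the Chebotarev density theorem, the Tate module of $E$ would be absolutely reducible over $F$. This contradicts Serre's theorem~\cite{Ser}, as $E$ has no complex multiplication.

The form is therefore cuspidal. It provides a cuspidal representation $\pi_F$ which agrees with $\sigma_F$ away from $S$ and has a $K_S$-fixed vector. There are only finitely many possibilities for the algebras $F\otimes\Q_p$ with $p\in S$, and hence for $\varphi_S$ and $K_S$. So the conductor of $\pi_F$ is bounded in terms of $d$. This completes the induction. \qed

\section{Central values}

For a number field $F$ and an Artin representation $\tau$ over $F$, let $L^S(F,\tau,s)$ be $L(E/F,\tau,s)$ with its Euler factors above $S$ removed. At $s=1$, the factors removed are non-zero algebraic numbers, and they are compatible with the action of $\Aut(\C)$ on $\tau$. So we may work with $L^S$ throughout. If $\chi$ is a finite order Hecke character, Theorem~\ref{thm:bc} gives
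\[
L^S(F,\chi,s)=L^S(s-\tfrac12,\pi_F\otimes\chi),
\]
which is entire. By Brauer's theorem, every $L^S(F,\tau,s)$ is meromorphic.

We call a function $r$ of a representation, or of a tuple of representations, \emph{equivariant} if $r(\tau)^\iota=r(\tau^\iota)$ for all $\iota\in\Aut(\C)$. Its values are then algebraic. For Dirichlet characters, $g(\xi_1\xi_2)/g(\xi_1)g(\xi_2)$ is equivariant.

\begin{prop}\label{prop:hida}
Let $F$ be totally imaginary. There is $P_F\in\C^\times$ such that
\[
\chi\longmapsto\frac{L^S(F,\chi,1)}{g(\chi)P_F}
\]
is an equivariant function of the finite order Hecke character $\chi$.
\end{prop}

\begin{proof}
The representation $\pi_F$ is cuspidal and cohomological with trivial coefficients. Almost all of its Hecke eigenvalues are rational, so it is fixed by $\Aut(\C)$, by strong multiplicity one. The statement is then Hida's rationality theorem for $\GL_2$ over a number field~\cite{Hid}; see also the case $n=2$ of~\cite[Theorem 1.1]{Rag}. There is a single period because $F$ has no real place. The theorem is usually stated with the Gauss sum of $\chi$ over $F$, which transforms under $\Aut(\C)$ in the same way as $g(\chi)$. The local factors of $\pi_F\otimes\chi$ above $S$ are finite, non-zero and equivariant at the centre, so they may be omitted.
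\end{proof}

The period $P_F$ is defined using the cohomology of a locally symmetric space, and it has no evident relation to $\Omega$. We compare the two by arranging that all the unknown periods cancel.

\begin{theorem}\label{thm:deligne}
Let $K$ be an imaginary abelian field and let $L/K$ be a finite Galois extension with $L(E/L,1)\neq0$. Then $R(\tau)$ is finite, non-zero and equivariant for representations $\tau$ of $\Gal(L/K)$. It is also equivariant for $\tau=\Ind_F^K\chi$, where $K\subset F\subset L$ and $\chi$ is any finite order Hecke character of $F$.
\end{theorem}

\begin{proof}
Let $J\subset\Gal(L/K)$ be a nilpotent subgroup. Then
\[
L^S(L,1,s)=\prod_{\rho}L^S(L^J,\rho,s)^{\dim\rho},
\]
where $\rho$ runs over the irreducible representations of $J$. These are monomial, so all the factors are entire. Therefore none of them vanishes at $s=1$.

Let $\tau$ be a representation of $\Gal(L/K)$. By Brauer's theorem in degree zero~\cite[\S1]{Del73}, we can write
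\[
\tau-(\dim\tau)\,1=\sum_in_i\Ind_{F_i}^K(\chi_i-1),
\]
where $n_i\in\Z$, the groups $\Gal(L/F_i)$ are nilpotent, and the $\chi_i$ are characters of these groups. Hence
\begin{equation}\label{eq:brauer}
L^S(K,\tau,s)=L^S(K,1,s)^{\dim\tau}\prod_i\left(\frac{L^S(F_i,\chi_i,s)}{L^S(F_i,1,s)}\right)^{n_i}.
\end{equation}
Taking $\tau$ to be the regular representation shows that $L^S(K,1,1)\neq0$. So~\eqref{eq:brauer} is finite and non-zero at $s=1$ for every $\tau$.

By Proposition~\ref{prop:hida}, the quantity
\begin{equation}\label{eq:ratio}
\frac{L^S(F_i,\chi_i,1)}{g(\chi_i)\,L^S(F_i,1,1)}
\end{equation}
is equivariant. The determinant of $\Ind_{F_i}^K(\chi_i-1)$ is the restriction of $\chi_i$ to $\A_K^\times$~\cite[\S1]{Del73}. So $g(\tau)/\prod_ig(\chi_i)^{n_i}$ is equivariant. It follows that $L(E/K,\tau,1)/g(\tau)L(E/K,1)^{\dim\tau}$ is equivariant.

It remains to identify $L(E/K,1)$. Let $\Omega^+$ and $\Omega^-$ be the real and purely imaginary periods of $E$, so that $\Omega^+\Omega^-\in i\Omega\,\Q^\times$. For Dirichlet characters $\xi$, the ratio $L(E,\xi,1)/g(\xi)\Omega^{\xi(-1)}$ is equivariant~\cite{Shi77}. Multiply over the characters of $\Gal(K/\Q)$. Half of them are odd, and the product of their Gauss sums is $i^{[K:\Q]/2}|d_K|^{1/2}$. So $L(E/K,1)\in\Q^\times\Omega_K$, which proves the first assertion.

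For the second, we now know that $R(\Ind_F^K1)$ is a non-zero rational number. Multiplying it by the ratio~\eqref{eq:ratio} for $F$ and $\chi$ gives $R(\Ind_F^K\chi)$, up to an equivariant quotient of Gauss sums.
\end{proof}

\begin{cor}\label{cor:bsd}
Let $K$ be an imaginary abelian field and let $L/K$ be a finite Galois extension. Then $L(E/L,1)/\Omega_L\in\Q$. If this number is non-zero, then $L(E/F,1)/\Omega_F\in\Q^\times$ for every field $F$ between $K$ and $L$.
\end{cor}

\begin{proof}
We have seen that $L(E/L,s)$ is meromorphic, and holomorphic at $s=1$. If it vanishes there, we are done. Otherwise apply Theorem~\ref{thm:deligne} to $\tau=\Ind_F^K1$, which is fixed by $\Aut(\C)$. We get
\[
L(E/F,1)\in\Q^\times g(\tau)\,\Omega_K^{[F:K]} .
\]
The character $\det\tau$ corresponds to $K(\sqrt D)$, where $D$ is the discriminant of a basis of $F/K$. Its restriction to the id\`eles of $\Q$ corresponds to the square root of the positive number $N_{K/\Q}D$. Modulo squares, $N_{K/\Q}D$ equals $|d_F|/|d_K|^{[F:K]}$. Hence $g(\tau)\Omega_K^{[F:K]}\in\Q^\times\Omega_F$.
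\end{proof}

\end{document}
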